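\documentclass[11pt]{amsart}
\usepackage{amssymb,booktabs}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\title{A strongly aperiodic convex monotile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a convex polytope that tiles a Euclidean space of large dimension by congruent copies, but admits no tiling with an infinite symmetry group. Mirror images are allowed and no matching rules are imposed. The polytope belongs to a family that simulates arbitrary Wang tiles, so it is undecidable whether a rational convex polytope tiles space. The tilings are stacks of lattice layers placed above each other's holes.
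\end{abstract}

\maketitle

\section{Introduction}

In 2026 Ahrend and Dutour Sikiri\'c \cite{AD} obtained record coverings and quantizers by extending a construction of Cohn, Kumar, and Sch\"urmann \cite{CKS}. Cosets of a lattice are stacked in layers, each above the holes of the previous one, and the stack is rescaled in one direction. The result need not be a lattice, yet its cells can remain congruent. The surface between two such layers is a zigzag, because
\[
 \dist(s,\Z)^2-\dist(s,\tfrac12+\Z)^2=\dist(s,\Z)-\tfrac14 .
\]

In this paper we apply this stacking to tiling problems, with three changes.
\begin{itemize}
\item The layers are indexed by a planar lattice instead of $\Z$.
\item The zigzags have small, unequal heights, which carry information from layer to layer.
\item Neighbouring layers are turned against each other through irrational angles.
\end{itemize}
The cells are still convex and congruent, and their shape forces the stacking. This solves the einstein problem for convex tiles in high dimension.

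\begin{theorem}\label{thm:main}
There are a dimension $d$ and a convex polytope $P\subset\R^d$ with rational vertices such that translated and rotated copies of $P$ tile $\R^d$, and every tiling of $\R^d$ by congruent copies of $P$, mirror images allowed, has a finite symmetry group.
\end{theorem}

\begin{theorem}\label{thm:undec}
No algorithm decides, given $d$ and a rational convex polytope in $\R^d$, whether congruent copies of the polytope tile $\R^d$.
\end{theorem}

The dimension in Theorem~\ref{thm:main} is very large, and we have not computed it. Small dimensions remain open.

Section~\ref{sec:problems} recalls the problems and the known results. In Section~\ref{sec:family} we define the polytopes and construct tilings. Section~\ref{sec:ridges} determines how copies can meet along a ridge, and Section~\ref{sec:layers} deduces that every tiling is a stack of layers. Both theorems are proved in Section~\ref{sec:sym}.

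\section{Tiling problems}\label{sec:problems}

A \emph{tiling} by a body $P\subset\R^d$ is a family of congruent copies of $P$ that cover $\R^d$ and have disjoint interiors. The body is a \emph{strongly aperiodic monotile}, or \emph{einstein}, if it admits a tiling, but none with a symmetry of infinite order.

Without convexity, much is known. Socolar and Taylor \cite{ST} found a disconnected planar example, and Smith, Myers, Kaplan, and Goodman-Strauss \cite{SMKG} found a polygon. A non-convex example in $\R^3$ has been announced by Tsiokos \cite{Tsi}. For translations alone, Greenfeld and Tao constructed a tile with no fully periodic tiling \cite{GT1}, and proved undecidability when the dimension is part of the input \cite{GT2}. Greenfeld and Kolountzakis \cite{GK} showed that such an aperiodic tile can be connected.

For convex bodies the known results mostly point the other way. A convex body that tiles by translations also tiles by a lattice, by the theorem of Venkov \cite{Ven} and McMullen \cite{McM}. Rao's computer-assisted classification \cite{Rao} leaves no convex einstein in the plane. The closest earlier result is the Schmitt--Conway--Danzer biprism \cite{Dan}. It is convex, and its tilings have no translational symmetry provided that mirror images are forbidden. It does admit tilings invariant under a screw motion. We know of no earlier strongly aperiodic convex monotile in any dimension, and of no undecidability result for tilings by a single convex body.

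The irrational turn between layers is borrowed from the biprism. Hiding a $3$-colouring by permuting its colours is the device of Goldreich, Micali, and Wigderson \cite{GMW}. Superposing shifted copies of one configuration is in the spirit of \cite{GT1}.

We use three published results.
\begin{itemize}
\item Berger \cite{Ber}: it is undecidable whether a finite set of Wang tiles tiles the plane, and some set tiles it but not doubly periodically. By the pigeonhole principle, no tiling by such a set has a nonzero period.
\item Garey, Johnson, and Stockmeyer \cite{GJS}: there is a plane graph with vertices $a,b,a',b'$, in this order on its outer face, such that colours on these four extend to a proper $3$-colouring exactly when $a,a'$ have equal colours and $b,b'$ have equal colours.
\item Tarski \cite{Tar}: the first-order theory of the ordered field $\R$ is decidable.
\end{itemize}

\section{A family of polytopes}\label{sec:family}

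We first bring Wang tiles into a form that a single tile can carry. The vectors $\rho_0=(1,0)$, $\rho_1=(1,1)$, $\rho_2=(0,1)$ define a triangular grid on $\Z^2$. A \emph{pattern} of period $L\ge3$ declares each position $p\in(\Z/L)^2$ active or blank, and marks each edge between active positions with $=$ or $\ne$. A \emph{label} is a pair $(p,a)$, where $a\in\{1,2,3\}$ if $p$ is active and $a=0$ if $p$ is blank.

Put $m=6L^2$. For $k=0,1,2$ define a multiset $E_k$ of $m$ ordered pairs of labels. For each position $p$ and each permutation $\pi$ of $\{1,2,3\}$ it contains
\[
 \bigl((p,\pi(1)),\,(p+\rho_k,\pi(i))\bigr),
\]
where $i=2$ if this edge is marked $\ne$, and $i=1$ otherwise. At blank positions the colour is replaced by $0$. The first entries of $E_k$ form a multiset $A$ that does not depend on $k$, and the second entries form the same multiset. A labelling $c$ of $\Z^2$ is \emph{admissible} if $(c(x),c(x+\rho_k))\in E_k$ for all $x$ and $k$.

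\begin{lemma}\label{lem:wang}
From a set of Wang tiles one can compute a pattern that has an admissible labelling if and only if the set tiles the plane. An admissible labelling with a nonzero period yields a Wang tiling with a nonzero period. If there is an admissible labelling, then there are $m$ of them, $c_1,\dots,c_m$, such that
\begin{equation}\label{eq:latin}
 \bigl\{(c_j(x),c_j(x+\rho_k)):1\le j\le m\bigr\}=E_k
\end{equation}
as multisets, for all $x$ and $k$.
\end{lemma}

\begin{proof}
Wang tilings are the solutions of a $\Z^2$-periodic system of Boolean clauses, with one variable for each square and each tile. Apply the usual reduction of satisfiability to $3$-colouring, with one reference triangle for each square. Join each vertex of this triangle to the two non-corresponding vertices of each neighbouring one, so that all reference triangles are coloured alike. We obtain a periodic graph whose $3$-colourings encode exactly the Wang tilings.

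Draw this graph periodically and replace each crossing by the graph of \cite{GJS}. Redraw the resulting plane graph on a fine triangular grid, with period $L$. Each vertex becomes a finite connected set of active points, and two such sets are adjacent exactly when the vertices are. Mark edges inside a set with $=$ and edges between sets with $\ne$. Up to a shift, admissible labellings are now the same as $3$-colourings. A period of a labelling preserves positions, so it lies in $L\Z^2$ and gives a period of the Wang tiling.

For \eqref{eq:latin}, take one admissible labelling, shift it by each of the $L^2$ residues, and permute the colours in all six ways.
\end{proof}

Number the labels, and give the $i$-th label the \emph{weight} $10^{4i}$. Let $\Lambda\subset\R^2$ be the lattice generated by
\[
 r_0=(6,0),\qquad r_1=(2,5),\qquad r_2=(-4,5),\qquad r_{k+3}=-r_k .
\]
Indices are taken modulo $6$, and $r_{k-1}+r_{k+1}=r_k$. Points of $\Lambda$ are called \emph{sites}, and two sites are \emph{adjacent} if they differ by some $r_k$. The Vorono\u{\i} cell $H$ of $\Lambda$ is a hexagon with three different edge lengths and three different angles. Put
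\[
 \alpha_0=\arccos\tfrac45,\quad \alpha_2=\arccos\tfrac{12}{13},\quad
 \alpha_1=\alpha_0+\alpha_2=\arccos\tfrac{33}{65},\quad \beta=\arccos\tfrac{15}{17},
\]
and $\alpha_{k+3}=\alpha_k$. These four angles are distinct and acute, with rational sines. Unique factorization in $\Z[i]$, applied to primes of norm $5,13,17,29,41$, shows that
\begin{equation}\label{eq:indep}
 \pi,\ \alpha_0,\ \alpha_2,\ \beta,\ \arg(2+5i),\ \arg(4+5i)
 \quad\text{are linearly independent over }\mathbb Q .
\end{equation}

Let $F=\R^{8m}$ and $d=8m+2$. Write points of $\R^d$ as $(y,\xi)\in\R^2\times F$. Split $F$ into $4m$ oriented coordinate planes, and choose two rational unit vectors $e_a$ in each. The indices $a$ are called \emph{slots}, and two slots in one plane are \emph{partners}.
\begin{itemize}
\item For $k=0,1,2$, each pair in $E_k$ gets one plane. Its two slots are \emph{outer} slots. They are \emph{attached} to the sites $-r_k$ and $r_k$, and carry the weights $w_a$ of the first and second label, respectively. The second vector is the first one turned through $\alpha_k$.
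\item Each label in $A$ gets one plane. It contains a \emph{central} slot, attached to the site $0$ and carrying the weight of the label. Its partner, obtained by turning through $\beta$, is \emph{idle}: it has no site and no weight.
\end{itemize}
Thus each of the seven sites $0,r_0,\dots,r_5$ has $m$ slots, with the same multiset of weights. Distinct slots attached to equal or adjacent sites have orthogonal vectors.

Put $x_a=\ip{e_a}{\xi}$ and $W=\{\xi:|x_a|\le\frac12\text{ for all }a\}$. The \emph{mid-plane} of $a$ is $\{x_a=0\}$, and its \emph{walls} are $\{x_a=\pm\frac12\}$. The \emph{grid} $\Gamma_a$ is $\{x_a\in\Z\}$ for a central slot and $\{x_a\in\frac12+\Z\}$ for an outer slot. For $\varepsilon\ge0$ define
\begin{equation}\label{eq:phi}
 \psi_u=-\varepsilon\sum_{a\text{ attached to }u}w_a\dist(\,\cdot\,,\Gamma_a),\qquad
 \varphi_k=\tfrac12|r_k|^2-\ip{y}{r_k}+\psi_0-\psi_{r_k},
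\end{equation}
and
\[
 P_\varepsilon=\{(y,\xi):\xi\in W,\ \varphi_0\ge0,\dots,\varphi_5\ge0\}.
\]
On $W$ the distance to $\Gamma_a$ is $|x_a|$ for a central slot and $\frac12-|x_a|$ for an outer slot. Hence each $\varphi_k$ is concave there, and $P_\varepsilon$ is a convex polytope. It is rational for rational $\varepsilon$, and $P_0=H\times W$. We always assume that $\varepsilon$ times the total weight of $A$ is at most $1$, so that $-\frac12\le\psi_u\le0$.

\begin{lemma}\label{lem:exist}
If the pattern has an admissible labelling, then translated and rotated copies of $P_\varepsilon$ tile $\R^d$.
\end{lemma}

\begin{proof}
Assign one of the $4m$ planes to each pair consisting of a coset of $2\Lambda$ in $\Lambda$ and an index $j\le m$. Identify each coset with $\Z^2$ so that the step $2r_k$ corresponds to $\rho_k$. Suppose the site $u$ corresponds to $x=(x_1,x_2)$. Let $f_{u,j}$ be the unit vector at angle $x_1\alpha_0+x_2\alpha_2$ in the $j$-th plane of its coset. Give it the weight of $c_j(x)$ and the grid $\{\ip{f_{u,j}}{\xi}\in\Z\}$. Now \eqref{eq:phi} defines $\psi_u$ on $F$ for every $u\in\Lambda$.

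For each $\xi$, the hexagons
\[
 H_v(\xi)=\{y:\ip{y-v}{r_k}\le\tfrac12|r_k|^2+\psi_v(\xi)-\psi_{v+r_k}(\xi)\text{ for all }k\},\qquad v\in\Lambda,
\]
tile $\R^2$. Indeed, they are the cells of a power diagram in which no edge of the hexagonal tiling has disappeared. The length of the $k$-th edge is a positive multiple of
$-\ip{r_{k-1}}{r_{k+1}}+\psi_v+\psi_{v+r_k}-\psi_{v+r_{k-1}}-\psi_{v+r_{k+1}}\ge11$.

Cut the layer $\{(y,\xi):y\in H_v(\xi)\}$ along three families of hyperplanes:
\[
 \ip{f_{v,j}}{\xi}\in\tfrac12+\Z,\qquad \ip{f_{v+r_k,j}}{\xi}\in\Z,\qquad \ip{f^*_{v,j}}{\xi}\in\Z,
\]
where $f^*_{v,j}$ is $f_{v,j}$ turned through $\beta$. The sites $v,v+r_0,v+r_1,v+r_2$ represent the four cosets, and $f_{v+r_k,j}$ is $f_{v-r_k,j}$ turned through $\alpha_k$ for $k=0,1,2$. By \eqref{eq:latin}, every piece is obtained from $P_\varepsilon$ by permuting and rotating the $4m$ planes and then translating. These maps preserve orientation.
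\end{proof}

In this tiling the centres of each layer form a coset of a lattice. In the coordinates $\ip{f_{v,j}}{\xi}$ they are integral for layer $v$ and half-integral for its six neighbours. So the neighbours lie above the holes of layer $v$.

\section{Ridges and dihedral angles}\label{sec:ridges}

Call the part of $\partial P_\varepsilon$ where $\varphi_k=0$ the \emph{side} $k$. Its facets have outer normals
\[
 \nu_k=\Bigl(r_k,\ \varepsilon\sum\pm w_ae_a\Bigr),
\]
where $a$ runs over the slots attached to $0$ and $r_k$, and the signs are those of $x_a$. We say that these slots \emph{occur} on side $k$. Let $\sigma$ be the sum of the squared weights in $A$. For facets that meet along a ridge,
\begin{equation}\label{eq:gram}
 |\nu_k|^2=|r_k|^2+2\varepsilon^2\sigma,\qquad
 \ip{\nu_k}{\nu_{k+1}}=\ip{r_k}{r_{k+1}}+\varepsilon^2\sigma .
\end{equation}

A \emph{corner} is a ridge between two different sides. If a slot occurs on a side, then the side meets its mid-plane in \emph{folds} and its walls in \emph{seams}. These ridges have the weight of the slot. Table~\ref{tab:angles} lists all dihedral angles.

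\begin{table}[h]
\centering
\begin{tabular}{ll}
\toprule
Ridge & Dihedral angle\\
\midrule
corner & $\pi-\angle(\nu_k,\nu_{k+1})$\\
fold & $\pi-2\delta_k(w)$\\
seam & $\frac\pi2+\delta_k(w)$\\
other ridge of a side and a wall & $\frac\pi2$,\quad $\frac\pi2\pm\delta_k(w\cos\alpha_k)$,\quad $\frac\pi2\pm\delta_k(w\cos\beta)$\\
ridge of two walls & $\frac\pi2$,\quad $\alpha_k$,\quad $\pi-\alpha_k$,\quad $\beta$,\quad $\pi-\beta$\\
\bottomrule
\end{tabular}
\caption{Dihedral angles of $P_\varepsilon$. Here $w$ is a weight and $\delta_k(t)=\arcsin(\varepsilon t/|\nu_k|)$.}
\label{tab:angles}
\end{table}

A relatively interior point of a polyhedron $Q$ is \emph{generic} if it avoids every face, of the polytopes under consideration, that meets $Q$ in a set of lower dimension. Near such a point, each of these polytopes is invariant under small translations parallel to $Q$.

\begin{lemma}\label{lem:ridge}
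Let $\varepsilon$ be sufficiently small. Suppose that non-overlapping copies of $P_\varepsilon$ cover a neighbourhood of a generic point of a ridge.
\begin{enumerate}
\item[(a)] If the ridge is a corner, then exactly three tiles meet there. They have corners there, with three different angles. This includes $\varepsilon=0$.
\item[(b)] If $\varepsilon>0$ and the ridge is a fold or a seam, then exactly three tiles meet there. One has a fold and two have seams, all of the same weight. The latter two meet along the mid-plane of the slot of the fold.
\end{enumerate}
\end{lemma}

\begin{proof}
The angles around the point sum to $2\pi$, where a tile containing the point in the interior of a facet contributes $\pi$. Only finitely many combinations are possible, and the sum of each is analytic in $\varepsilon$. So for small $\varepsilon>0$ only combinations whose sum is identically $2\pi$ can occur.

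At $\varepsilon=0$ the corner angles are $\pi-\theta$, $\pi-\theta'$ and $\theta+\theta'$, where $\theta=\arg(2+5i)$ and $\theta'=\arg(4+5i)$. By \eqref{eq:indep} they occur equally often. One of each already gives $2\pi$, which proves (a).

In (b) there is therefore no corner. The terms linear in $\varepsilon$ have the form $cw/|r_k|$. Here $c=1$ for a seam and $c=-2$ for a fold, and otherwise $\pm c$ is $0$ or one of $\frac45,\frac{12}{13},\frac{33}{65},\frac{15}{17}$. There are at most four terms, and their sum is zero.

The lengths $6,\sqrt{29},\sqrt{41}$ are rationally independent, and so are their reciprocals. Moreover $1105c$ is an integer, and the weights are distinct powers of $10^4$. Hence the coefficients $c$ sum to zero separately for each weight and each $k$ modulo $3$. No signed sum of at most three of the four cosines, repetitions allowed, is a nonzero integer. This is seen by clearing denominators and reducing modulo $5$, $13$ and $17$.

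Thus for each weight there are twice as many seams as folds. One fold and two seams already give $2\pi$. The two seams have equal angles, so their common facet bisects the angle outside the fold. This bisector is the mid-plane.
\end{proof}

\section{The layer structure}\label{sec:layers}

For each tile $T$ we choose an isometry from $P_\varepsilon$ onto $T$. It transports slots, grids and the functions \eqref{eq:phi} to $T$. It also transports the coordinate $y$ to an affine map $y_T\colon\R^d\to\R^2$. If $y_T=\pm(y-v)$ with $v\in\Lambda$, we say that $T$ lies in \emph{layer} $v$. Its central slots are then attached to $v$, and its outer slots to the corresponding sites $v\pm r_k$.

\begin{proposition}\label{prop:local}
For all sufficiently large $n$ the following holds with $\varepsilon=1/n$. Suppose that a packing by copies of $P_\varepsilon$ contains $P_\varepsilon$ and covers the ball of radius $n$ about the origin. Let $T$ be a member at distance at most $7$ from $P_\varepsilon$. Then
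\begin{enumerate}
\item[(i)] $T$ lies in a layer, and
\item[(ii)] if $T$ and $P_\varepsilon$ both have slots attached to a site, then these slots have the same grids and weights.
\end{enumerate}
\end{proposition}

The proof occupies this section. Suppose that the statement fails for infinitely many $n$. Along a subsequence the packings, with their isometries, converge to a tiling by copies of $P_0=H\times W$. Each limit tile $T$ is a limit of tiles $T^n$, and inherits slots, weights and grids from them. We say that a statement about finitely many limit tiles holds \emph{exactly} if it holds for the $T^n$ for all large $n$. It suffices to prove that (i) and (ii) hold exactly for any two limit tiles.

Let $\mathcal S$ be the set of limit tiles that can be reached from $P_0$ by repeatedly crossing $(d-1)$-dimensional pieces of sides.

\begin{lemma}\label{lem:layers}
Each tile of $\mathcal S$ has the form $(v+H)\times X$, where $v\in\Lambda$ and $X\subset F$ is a copy of $W$, called its \emph{box}. Tiles that meet across a side lie in adjacent layers. The union $U$ of the boxes in layer $v$ does not depend on $v$.
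\end{lemma}

\begin{proof}
Take a tile $(v+H)\times X$ and a generic $\xi\in X$. By Lemma~\ref{lem:ridge}(a), three corners meet at each vertex of $(v+H)\times\{\xi\}$. Corners are parallel to $F$, so the other two tiles also cut $\R^2\times\{\xi\}$ in hexagons congruent to $H$.

Two of these hexagons that share part of an edge from a common vertex share the whole edge. Otherwise a corner would lie in the interior of a facet, against Lemma~\ref{lem:ridge}(a). Their angles at the common vertex differ, and $H$ has three different edge lengths. So they are translates of each other. By induction, $\R^2\times\{\xi\}$ is tiled by the hexagons $u+H$, $u\in\Lambda$, each cut from a tile of $\mathcal S$.
\end{proof}

The same argument applies with any limit tile in place of $P_0$. For $T$ in layer $v$ and $u$ adjacent to $v$, write $\varphi_{T,u}$ for the function \eqref{eq:phi} of the side of $T^n$ that faces $u$.

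\begin{lemma}\label{lem:corner}
Let $T,T'\in\mathcal S$ lie in adjacent layers $v,v'$, let $\xi$ be a generic point of both boxes, and let $u$ be adjacent to both $v$ and $v'$. For large $n$, the affine pieces of the functions near $\xi$ satisfy
\begin{equation}\label{eq:corner}
 \varphi_{T',v}=-\varphi_{T,v'},\qquad \varphi_{T',u}=\varphi_{T,u}-\varphi_{T,v'} .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ridge}(a) at a generic point of a corner of $T^n$, close to the common vertex of the three hexagons above $\xi$. The three tiles there are the approximants of the three limit tiles. So all four affine functions vanish on the same flat of codimension two, and it suffices to compare normals.

Let $\nu$ and $\tilde\nu$ be the normals of $T^n$ towards $v'$ and $u$. By \eqref{eq:gram}, the normal of $T'^n$ towards $v$ has the same length as $\nu$, so it equals $-\nu$. Its normal towards $u$ lies in the span of $\nu$ and $\tilde\nu$. By \eqref{eq:gram} again, it has the same length as $\tilde\nu-\nu$ and the same inner product with $\nu$. Both vectors converge to $u-v'$, so they are equal for large $n$.
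\end{proof}

\begin{lemma}\label{lem:marks}
Let a tile of $\mathcal S$ have a slot attached to $u$. Let $\xi$ be a generic point of the section of its box by the mid-plane or a wall of this slot. Then $\xi$ is interior to $U$. In layer $u$ and in the six adjacent layers, every box containing $\xi$ has a slot attached to $u$ with the same weight and exactly the same grid. The point $\xi$ lies on the mid-plane of that slot in layer $u$ and on its walls in the other six layers, or vice versa.
\end{lemma}

\begin{proof}
Choose a side on which the slot occurs. A generic point of this side above $\xi$ is a limit of generic points of folds or seams. Lemma~\ref{lem:ridge}(b) gives a tile $S^n$ with a fold and two tiles with seams. The limit point is interior to a side of $S$. By Lemma~\ref{lem:layers}, applied to $S$, the other two tiles face $S$ with their sides and lie in one adjacent layer. Hence all three belong to $\mathcal S$, and the mid-plane of $S^n$ is a wall of the other two.

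Let $S'$ be one of these two, let $v,v'$ be the layers of $S,S'$, and let $z$ be adjacent to both. Let $e$ be the vector of the slot of the fold. The slot of the seam has vector $\pm e$. Each of these two slots is attached to $v$ or to $v'$. Differentiate the identity $\varphi_{S',z}=\varphi_{S,z}-\varphi_{S,v'}$ in the direction $e$.

If the slot of $S$ is central, the two terms on the right cancel, so the slot of $S'$ is not central. If the slot of $S$ is outer, only the second term contributes, so the slot of $S'$ is central. In both cases the two slots are attached to the same site. One is central, the other is outer, and a mid-plane of one is a wall of the other. Hence their grids are exactly equal.

This lets us pass from an outer slot to layer $u$, and from layer $u$ across each of its six sides.
\end{proof}

Now fix adjacent sites $v$ and $v'=v+r_k$, with common neighbours $u^+$ and $u^-$. For a tile in layer $v$ or $v'$, call the slots attached to these four sites \emph{shared}. There are $s=4m$ of them, one in each plane of the tile, and their vectors are orthonormal. The angle between a shared slot and its partner depends only on the site and the layer. For the sites $v,v'$ it is $\beta$ in one layer and $\alpha_k$ in the other. For $u^\pm$ it is $\alpha_{k-1}$ in one layer and $\alpha_{k+1}$ in the other. In particular,
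\begin{equation}\label{eq:differ}
 \text{for each of the four sites, the two layers have different acute angles.}
\end{equation}

Cut the boxes of both layers along the mid-planes of their shared slots, and call the pieces \emph{cells}. Each cell is an orthogonal product of $s$ parallelograms. On a cell, the distances to the grids of the shared slots are affine functions $q_1,\dots,q_s$ with range $[0,\frac12]$. The facets $q_i=0$ and $q_i=\frac12$ are called \emph{hard}. By Lemma~\ref{lem:marks}, a hard facet never meets the interior of a cell of the other layer. Two cells \emph{agree} if, up to order, they have the same sites, the same weights, and exactly the same affine functions $q_i$.

\begin{lemma}\label{lem:core}
Let $x$ be a generic point of a face of a cell $C$ that is the intersection of $t\in\{s-1,s\}$ hard facets. Let $C'$ be a cell of the other layer that overlaps $C$ arbitrarily close to $x$. Then $C'$ coincides with $C$ near $x$, and it agrees with $C$.
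\end{lemma}

\begin{proof}
Project along the face. The tangent cone of $C$ becomes the nonnegative orthant in $\R^t$. The tangent cone $K$ of $C'$ lies in this orthant, since hard facets cannot be crossed. Thus $K$ is pointed, and so it is an orthogonal product of rays and plane sectors.

Orthogonal vectors with nonnegative coordinates have disjoint supports. Counting dimensions, each ray is a coordinate ray, and each sector lies in a coordinate quadrant. Suppose there is a sector. Then $K$ has a ridge with an acute angle inside a ridge of the orthant. At a generic point of it, cells of the other layer divide a right angle into several of their dihedral angles. So $\pi/2$ is a sum of angles among $\alpha_0,\alpha_1,\alpha_2,\beta$, contradicting \eqref{eq:indep}. Hence $K$ is the whole orthant.

By Lemma~\ref{lem:marks}, the two cells have $t$ shared slots in common, with the same sites, weights and functions $q_i$. Suppose that one slot remains on each side. Both tiles have the same multiset of weights at each site, so the two remaining slots have the same site and weight. For the tiles $T$ in layer $v$ and $T'$ in layer $v'$, Lemma~\ref{lem:corner} gives
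\[
 \varphi_{T,u^+}+\varphi_{T,u^-}-\varphi_{T,v'}=\varphi_{T',u^+}+\varphi_{T',u^-}-\varphi_{T',v}.
\]
Each side equals $-\ip{r_{k-1}}{r_{k+1}}+\psi_v+\psi_{v'}-\psi_{u^+}-\psi_{u^-}$, computed from the slots of its own tile. Cancelling the $s-1$ common terms shows that the remaining functions $q_i$ are exactly equal too.
\end{proof}

\begin{lemma}\label{lem:prism}
Let $C$ be a cell. In each of the two layers, the cells that agree with $C$ cover the prism $\{\xi:0\le q_i(\xi)\le\frac12\text{ for all }i\}$. In particular, overlapping cells agree.
\end{lemma}

\begin{proof}
Let $\mathcal C$ and $\mathcal C'$ be these two families of cells. Write the prism as $Q\times Z$, where $Q=[0,\frac12]^s$ has coordinates $q_i$ and $Z$ is the orthogonal complement. The fibre of a cell over $q\in Q$ is a rectangular box in $Z$, whose $i$-th axis lies in the plane of the $i$-th shared slot. When $q_i$ varies, the fibre slides along its $i$-th axis with speed $\cot\gamma$, where $\gamma$ is the angle between that slot and its partner. Call the two facets orthogonal to this axis \emph{of type} $i$.

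By Lemma~\ref{lem:core}, the two families cover the same set over every vertex and every edge of $Q$. We claim that over a vertex $q^0$ this set is all of $Z$. Otherwise take a generic boundary point $p$ of it. Exactly one cell of each family contains $(q^0,p)$, and $p$ lies on a single facet of each of the two fibres. Let the first facet have type $i$. Along the edge of $Q$ in direction $i$, the two facets must move with the same normal speed. The first has speed $\cot\gamma$. The second has speed $0$ or $\cot\gamma'$, where $\gamma'\ne\gamma$ by \eqref{eq:differ}. This contradiction proves the claim.

Now consider the whole boxes containing the cells of $\mathcal C$. They all lie over the same unit cube, whose centre is a vertex of $Q$. Their fibres form a packing of $Z$ over every interior point of this cube, and a tiling over its centre.

Suppose that they tile $Z$ over some interior point, and vary $q_i$ alone. Two fibres sharing a piece of a facet have the same normal velocity there. Otherwise they would overlap for one of the two directions of variation. Only facets of type $i$ have a nonzero normal velocity. So the $i$-th axis through a generic point of a fibre meets only fibres that slide along this line with one common velocity. The line therefore stays covered. Hence the fibres tile $Z$ for all values of $q_i$.

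Changing one coordinate at a time, we see that $\mathcal C$ covers the prism. The same argument applies to $\mathcal C'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
A generic point of a wall of a box is interior to $U$. This follows from Lemma~\ref{lem:prism} for an idle slot, and from Lemma~\ref{lem:marks} for all other slots. Hence $U=F$, and $\mathcal S$ contains every limit tile.

Let $T,T'$ lie in adjacent layers $v,v'$ and have overlapping boxes. By Lemma~\ref{lem:prism}, they have exactly the same functions $\psi$ at the four shared sites. Subtracting these from \eqref{eq:corner} leaves two identities between the linear parts in \eqref{eq:phi}. They say that $y_{T'}=\pm(y_T-r)$ exactly, where $r$ is the vector $r_k$ of the side of $T$ facing $T'$. Any two limit tiles are joined by a finite chain of such pairs. This proves (i).

For (ii), fix a site $u$ and two boxes in layer $u$ that share a piece of a wall. If the wall is idle for both, they have cells in a common prism, and these agree. Otherwise Lemma~\ref{lem:marks} gives a box in an adjacent layer that overlaps both. In either case their slots at $u$ have the same weights and exactly the same grids. By connectedness of $F$ this holds for any two boxes in layer $u$. Every box in an adjacent layer overlaps one of them, and (ii) follows.
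\end{proof}

\section{Computing the symmetry group}\label{sec:sym}

Fix $\varepsilon=1/n$ as in Proposition~\ref{prop:local}, and consider any tiling by $P=P_\varepsilon$. We may assume that $P$ is one of the tiles.

By (i) and connectedness, every tile lies in a layer. The point $(v,\xi)$ can only belong to a tile of layer $v$, so the projections of these tiles to $F$ tile $F$. By (ii), all tiles in layer $u$ and in the adjacent layers have the same slots at $u$. We may thus speak of the $m$ slots \emph{at the site} $u$, each with a grid, a label, and a unit normal defined up to sign. These data do not depend on the isometries chosen for the tiles, since the proposition holds for every choice. Hence symmetries of the tiling preserve them.

A tile in layer $u+r_k$ pairs the slots at $u$ with those at $u+2r_k$. Partners have normals at angle $\alpha_k$, and all other pairs are orthogonal. So the pairing does not depend on the tile.

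\begin{lemma}\label{lem:strand}
The slots split into $4m$ \emph{strands}. A strand contains one slot at each site of a coset of $2\Lambda$, and is closed under taking partners at the sites $u+2r_k$. Furthermore:
\begin{enumerate}
\item[(a)] The normals of a strand lie in one plane, and their directions are dense in it. These $4m$ planes are orthogonal and span $F$.
\item[(b)] The labels of a strand form an admissible labelling, possibly after the reflection $x\mapsto-x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the triangle $u$, $u+2r_0$, $u+2r_1$. Let $f$ be the normal of a slot at $u$, let $f'$ be that of its partner at $u+2r_0$, and let $f''$ be that of the partner of $f'$ at $u+2r_1$. Choose signs so that $\angle(f,f')=\alpha_0$ and $\angle(f',f'')=\alpha_2$. Then
\[
 \angle(f,f'')\le\alpha_0+\alpha_2=\alpha_1<\pi/2 .
\]
So $f$ and $f''$ are not orthogonal, and they must be partners. Equality follows, and therefore $f,f',f''$ are coplanar, with $f'$ in the middle. The triangles $u$, $u+2r_2$, $u+2r_1$ are treated in the same way. Since the pairing closes up around every triangle, it defines strands.

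Adjacent triangles share two independent normals, so a strand spans a single plane. They also share the sense of rotation. Thus the step $2r_k$ turns the normal line through $\eta\alpha_k$ for $k=0,1,2$, with one sign $\eta$ for the whole strand. By \eqref{eq:indep} the directions are dense.

Given two strands, take a tile whose layer lies in neither of their cosets. It has two partner slots from each strand, so the two planes are orthogonal. As $\dim F=8m$, this proves (a).

Along the step $2r_k$, the two labels form a pair of $E_k$, in this order or reversed. Accordingly their positions differ by $\rho_k$ or by $-\rho_k$. Since $L\ge3$, the relation $\pm\rho_0\pm\rho_2\equiv\pm\rho_1\pmod L$ forces the three signs on a triangle to be equal. So the sign is constant on the strand, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the pattern of an aperiodic set of Wang tiles. By Lemmas~\ref{lem:wang} and~\ref{lem:exist}, translated and rotated copies of $P$ tile $\R^d$.

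Let $G$ be the symmetry group of any tiling by $P$. Its elements have the form $(y,\xi)\mapsto(\pm y+\tau,\,g\xi)$, where $\tau\in\Lambda$ and $g$ is an isometry of $F$. They permute the finitely many strands. Pass to the subgroup of finite index that has the sign $+$ and fixes each strand. Then $\tau$ is a period of the labels of every strand. By Lemmas~\ref{lem:strand}(b) and~\ref{lem:wang}, $\tau=0$.

Hence $g$ preserves every grid. In the plane of a strand, its linear part preserves infinitely many lines, so it acts there as $\pm1$. On a further subgroup of finite index, $g$ is a translation by some $t\in F$. Then $\ip{f}{t}\in\Z$ for every normal $f$ of every strand, and Lemma~\ref{lem:strand}(a) gives $t=0$. So $G$ has a trivial subgroup of finite index, and is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Given a set of Wang tiles, compute its pattern. For fixed $n$, the assertion of Proposition~\ref{prop:local} involves only the tiles meeting a bounded set, and their number has a computable bound. It is therefore a first-order sentence over $\R$. Using \cite{Tar}, we can search for an $n$ for which it holds and for which $\varepsilon=1/n$ satisfies our standing bound. By the proposition the search ends.

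If the Wang tiles tile the plane, then $P_{1/n}$ tiles $\R^d$ by Lemma~\ref{lem:exist}. The converse follows from Lemmas~\ref{lem:strand}(b) and~\ref{lem:wang}. Berger's theorem completes the proof.
\end{proof}

\section*{Open questions}

Our dimension is $d=48L^2+2$, where $L$ is the period of a drawing of a large planar graph. A more economical encoding would reduce it, but this method does not come near small dimensions. We also do not know whether Theorem~\ref{thm:undec} holds in a fixed dimension.

Our tilings are not face-to-face, and the turning of the layers depends on this. It would be interesting to know whether a strongly aperiodic convex monotile can tile face-to-face. The most basic remaining case is the following.

\begin{question}
Is there a strongly aperiodic convex monotile in $\R^3$?
\end{question}

\section*{Tool and computational resource disclosure}

This paper was written by an AI system. The proofs use no machine computation.

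\end{document}
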